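# Normality of Uhlenbeck spaces and the blowup equations for every simple group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any simple, simply connected complex group. We prove that the Uhlenbeck spaces of framed $G$-bundles on the plane are normal, and we give explicit generators of their coordinate rings. We also prove that the characters of these rings satisfy the Nakajima–Yoshioka blowup equations. This determines the $K$-theoretic Nekrasov partition function of pure gauge theory for every $G$ and every instanton number.

## 1. Introduction

Let $G$ be a simple, simply connected complex group with Lie algebra $\mathfrak g$, maximal torus $T$ and dual Coxeter number $h$. Let $M_d$ be the moduli space of $G$-bundles on $\mathbb P^2$ of instanton number $d$, framed (trivialized) along the line at infinity $\ell$. It is also the space of based maps of degree $d$ from $\mathbb P^1$ to the thick affine Grassmannian. The Uhlenbeck space $U_d\supset M_d$ of [BFG], taken with its reduced structure, is the corresponding analogue of a space of based quasi-maps.

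The torus $\mathbb T=(\mathbb C^*)^2\times T$ acts on $U_d$. The coordinates $x,y$ on $\mathbb A^2$ have weights $q_1,q_2$, and $z\in T$ acts on the framing. Put
$$Z_d(q_1,q_2,z)=\operatorname{ch}\mathbb C[U_d].$$
This is a rational function, and $Z=\sum_d Z_d\,\mathfrak q^d$ is the $K$-theoretic Nekrasov partition function.

For finite-dimensional flag varieties, Braverman and Finkelberg [BF1, BF2] determined the singularities of quasi-map spaces, proved cohomology vanishing, and identified the resulting characters with $q$-Whittaker functions. In [BF2] they propose extending the theory to affine Lie algebras in order to study $Z$. We carry out such an extension for $U_d$.

### Previous results

* Normality of $U_d$ is stated as an open question in the introduction of [BFG]. For classical groups, the ADHM models of $U_d$ are normal by work of Crawley-Boevey [CB] and Choy [Ch1, Ch2]. Exceptional groups have no such model.
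* Nakajima and Yoshioka proved the blowup equations for $SL_r$ [NY1, NY2], using smooth moduli spaces of torsion-free sheaves. For other groups they derived the cohomological version under conjectural assumptions on Uhlenbeck spaces [NY1, §9].
* Keller and Song [KS] extrapolated the $K$-theoretic equations to all $G$ and tested them. They are now widely used in physics. To my knowledge they had not been proved outside type $A$.

### New results

**Theorem A.** *For all $G$ and $d$, the variety $U_d$ is normal and has symplectic, hence rational Gorenstein, singularities. The ring $\mathbb C[U_d]=H^0(M_d,\mathcal O)$ is generated by the coefficients of the binary forms $t_1,\dots,t_d$ and $j_0,\dots,j_{d-1}$ defined in (2.3). Thus there is a closed embedding*
$$U_d\hookrightarrow\bigoplus_{r=1}^{d}S^r\mathbb C^2\ \oplus\ \bigoplus_{r=0}^{d-1}S^r\mathbb C^2\otimes\mathfrak g .$$

Generators of this form were predicted in [CFHM].

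Normalize the invariant form on the coroot lattice $Q$ so that short coroots have square $2$. For $\lambda\in Q$ put $d_\lambda=(\lambda,\lambda)/2$, let $\lambda^*=(\lambda,\cdot)$, and set
$$L_\lambda=\prod_{\substack{\alpha\text{ root}\\ \langle\alpha,\lambda\rangle>0}}\ \prod_{\substack{i,j\ge0\\ i+j<\langle\alpha,\lambda\rangle}}(1-z^{-\alpha}q_1^{-i}q_2^{-j})\prod_{\substack{i,j\ge1\\ i+j\le\langle\alpha,\lambda\rangle}}(1-z^{\alpha}q_1^{i}q_2^{j}).$$
Let $\Pi_d$ be the set of triples $\nu=(\lambda,d_1,d_2)\in Q\times\mathbb Z_{\ge0}^2$ with $d_\lambda+d_1+d_2=d$. Put
$$w_\nu=q_1^{d_1}q_2^{d_2}(q_1q_2)^{d_\lambda}z^{\lambda^*},\qquad
c_\nu=\frac{Z_{d_1}(q_1,\,q_2/q_1,\,zq_1^\lambda)\;Z_{d_2}(q_1/q_2,\,q_2,\,zq_2^\lambda)}{L_\lambda}.$$

**Theorem B (blowup equations).** *For all $G$ and $d$, and every integer $0\le a\le h$,*
$$Z_d=\sum_{\nu\in\Pi_d}w_\nu^{-a}\,c_\nu .$$

For $SL_r$ this is the case $k=0$ of [NY2, Theorem 2.4].

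**Corollary.** *The functions $Z_d$ are determined by $Z_0=1$ and*
$$Z_d=\sum_{\substack{\nu\in\Pi_d\\ d_1,d_2<d}}\frac{(1-q_1^d/w_\nu)(1-q_2^d/w_\nu)}{(1-q_1^d)(1-q_2^d)}\,c_\nu .$$
*Moreover, with $q_i=e^{\varepsilon_i}$, every coefficient of $\varepsilon_1\varepsilon_2\log Z$ is holomorphic at $\varepsilon_1=\varepsilon_2=0$ for regular $z$.*

The last statement is the regularity part of Nekrasov's conjecture in five dimensions.

Both theorems rest on the following geometry. Let $\widehat{\mathbb P}^2$ be the blowup at the origin, $C$ its exceptional curve, and $\widehat M_d$ the moduli space of framed $G$-bundles on it.

**Theorem C.** *There is a $\mathbb T$-variety $\widehat U_d\supset\widehat M_d$ with a projective birational equivariant morphism $\pi:\widehat U_d\to U_d$ and the following properties.*

1. *Its fixed points are indexed by $\Pi_d$. The formal neighbourhood of the point $(\lambda,d_1,d_2)$ is equivariantly isomorphic to that of the origin in $N_\lambda\times U_{d_1}\times U_{d_2}$. The vector space $N_\lambda$ and the actions are specified in §3.*
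2. *It is normal with rational Gorenstein singularities. The closure $E$ of the locus of bundles nontrivial on $C$ is a Cartier divisor, and $H^i(\widehat U_d,\mathcal O(aE))=0$ for $i>0$ and $a\le h$.*

Combining vanishing with localization is the method of [BF1] and [NY2]. Passing to large degree by adding defects also appears in [BF1] and, for Coulomb branches, in [MW]. There are three new ingredients:

* a deformation-theoretic proof of C(1);
* the use of $H^1(\mathcal O(-E))=0$ to lift functions from $M_{d-1}$ to $M_d$;
* a determination of all functions of degree at most $d$ on $M_d$.

We do not treat nontrivial 't Hooft flux or the full-flag affine zastava spaces of [BF2].

## 2. Preliminaries

Fix a faithful representation $V$ of $G$, taking $V=\mathbb C^2$ for $SL_2$. Let $\kappa$ be its Dynkin index, so that $\operatorname{tr}_V(\lambda^2)=\kappa(\lambda,\lambda)$. A $G$-bundle $P$ of instanton number $d$ has $c_2(V_P)=\kappa d$. An *Artin algebra* means a finite-dimensional local $\mathbb C$-algebra.

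### 2.1. ADHM schemes

We recall results from [Na, Ch. 2–3], [Ki] and [NY3, §1].

On $\mathbb P^2$, with $\ell=\{z_0=0\}$, a *datum* consists of $B_1,B_2\in\operatorname{End}W$, $I:V\to W$ and $J:W\to V$, where $\dim W=n$ and $[B_1,B_2]+IJ=0$. It defines the complex
$$W(-\ell)\xrightarrow{\ \mathsf a\ }(W^2\oplus V)\otimes\mathcal O\xrightarrow{\ \mathsf b\ }W(\ell),$$
$$\mathsf a=(z_0B_1-z_1,\ z_0B_2-z_2,\ z_0J)^t,\qquad \mathsf b=(z_2-z_0B_2,\ z_0B_1-z_1,\ z_0I).$$

Write $\widehat{\mathbb P}^2=\{z_1\zeta_2=z_2\zeta_1\}\subset\mathbb P^2\times\mathbb P^1$, and let $F\sim\ell-C$ denote a fibre of the map to $\mathbb P^1$. Here a datum consists of $B_1,B_2:W_1\to W_0$, $\delta:W_0\to W_1$, $I:V\to W_0$ and $J:W_1\to V$, where $\dim W_i=n$ and $B_1\delta B_2-B_2\delta B_1+IJ=0$. It defines the complex
$$W_0(-F)\oplus W_1(-\ell)\xrightarrow{\ \mathsf a\ }(W_0^2\oplus W_1^2\oplus V)\otimes\mathcal O\xrightarrow{\ \mathsf b\ }W_0(\ell)\oplus W_1(F),$$
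$$\mathsf a=\begin{pmatrix}\zeta_1&z_0B_1\\ \zeta_2&z_0B_2\\0&z_1-z_0\delta B_1\\0&z_2-z_0\delta B_2\\0&z_0J\end{pmatrix},\qquad
\mathsf b=\begin{pmatrix}z_2&-z_1&z_0B_2&-z_0B_1&z_0I\\ \delta\zeta_2&-\delta\zeta_1&\zeta_2&-\zeta_1&0\end{pmatrix}.\tag{2.1}$$

Let $S$ be either surface, and let $\Gamma$ be $GL(W)$ or $GL(W_0)\times GL(W_1)$ accordingly. Let $Y$ be the scheme of all data for the plane, and of semistable data for the blowup. Semistability refers to the character of the semi-invariant $\det B_1$. Denote the quotients $Y/\!/\Gamma$ by $\mathcal N_n$ and $\widehat{\mathcal N}_n$. Write $\mathcal E_\eta$ for the complex of $\eta\in Y$, placed in degrees $-1,0,1$.

**(a)** Off a finite set $\operatorname{Sing}\eta\subset S\setminus\ell$, the complex $\mathcal E_\eta$ is a vector bundle in degree $0$, framed by $V$. Let $Y^{\rm reg}$ be the locus where $\operatorname{Sing}\eta=\emptyset$. The group $\Gamma$ acts freely on it. The quotient is open in $Y/\!/\Gamma$ and is the fine moduli space of framed vector bundles with $c_1=0$, $c_2=n$.

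**(b)** Closed orbits correspond to pairs $(\mathcal V,\sum n_ip_i)$, consisting of a framed vector bundle with $c_1=0$ and an effective cycle on $S\setminus\ell$, with $c_2(\mathcal V)+\sum n_i=n$. The datum is a direct sum, $\mathcal E_\eta\cong\mathcal V\oplus\bigoplus\mathcal O_{p_i}[-1]^{\oplus n_i}$, and the stabilizer is $\prod GL_{n_i}$.

**(c)** The assignment $\eta\mapsto(\delta B_1,\delta B_2,\delta I,J)$ defines a projective morphism $\pi:\widehat{\mathcal N}_n\to\mathcal N_n$, and $\mathcal L=\det W_0\otimes(\det W_1)^{-1}$ descends to an ample line bundle. If $\sigma$ is the blowdown, then $\pi(\mathcal V)=((\sigma_*\mathcal V)^{\vee\vee},m\cdot0)$, where
$$m=\operatorname{length}\big((\sigma_*\mathcal V)^{\vee\vee}/\sigma_*\mathcal V\big)+\operatorname{length}R^1\sigma_*\mathcal V .$$

### 2.2. Other quoted facts

**(d)** [BFG] The variety $M_d$ is smooth and irreducible of dimension $2hd$. The space $U_d$ is the closure of $M_d$ in $\mathcal N_{\kappa d}$, and $U_d=\bigsqcup_m M_{d-m}\times S^m\mathbb A^2$.

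In particular the boundary has codimension $2h-2\ge2$. So the normalization of $U_d$ is
$$X_d=\operatorname{Spec}A_d,\qquad A_d=H^0(M_d,\mathcal O).$$
Dilations of the plane grade $A_d$ by nonnegative integers, with only the constants in degree $0$.

**(e)** [AHS, Kr] Every bundle in $M_1$ is induced from a long-root subgroup $SL_2$, and $M_1=\mathbb A^2\times O$, where $O\subset\mathfrak g$ is the minimal nilpotent orbit. Its closure $\overline O$ is normal.

**(f)** The stack $\operatorname{Bun}_G(\mathbb P^1)$ is smooth. Its points correspond to double cosets of the Weyl group in the affine Weyl group, and the codimension of a point is the length of the shortest representative. A nontrivial shortest representative begins and ends with $s_0$, so it cannot have length $2$.

Thus the nontrivial bundles form an irreducible divisor $\Theta$. Its open stratum is the bundle of type $\theta^\vee$, where $\theta$ is the highest root, and its other strata have codimension at least $3$ in the stack. The canonical section of $(\det R\Gamma(V_P(-1)))^{-1}$ has divisor $\kappa\Theta$. For the adjoint representation the divisor is $2h\Theta$ [KNR].

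### 2.3. $G$-structures

Let $A$ be an Artin algebra and $S^\circ\supset\ell$ the complement of a finite set in $S$. If a vector bundle $\mathcal V$ on $S^\circ_A$ is trivial along $\ell$, then
$$H^0(S^\circ_A,\mathcal V(-\ell))=0.\tag{2.2}$$
For $A=\mathbb C$ this holds because $\mathcal V$ is trivial on a general line. The general case follows by induction on the length of $A$.

Since $GL(V)/G$ is affine, there is a $GL(V)$-module $V'$ containing a vector $s$ with closed orbit and stabilizer $G$. A *$G$-structure* on a framed bundle $\mathcal V$ is a section of the associated bundle $\mathcal V'$ which equals $s$ on $\ell$. It is unique by (2.2). Applying (2.2) to the equations of the orbit shows that it takes values in the orbit. Hence framed vector bundles with a $G$-structure are the same as framed $G$-bundles.

**Lemma 1.** *There is a closed subscheme $Y^G\subset Y$ whose points over Artin algebras are those $\eta$ for which $\mathcal E_\eta$ has a $G$-structure on $S\setminus\operatorname{Sing}\eta$.*

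*Proof.* Such a subscheme is unique, so we may work locally on $Y$. Choose an ample curve $D=\ell$ or $D=\ell+F$ which misses all the sets $\operatorname{Sing}\eta$.

Sections of $\mathcal E'_\eta$ on the thickening $kD$ are represented by $\operatorname{Spec}\operatorname{Sym}\mathcal Q_k$, for a coherent sheaf $\mathcal Q_k$ on $Y$ [EGA III, 7.7.6]. For large $k$ we have $H^0(D,\mathcal E'_\eta(-kD)|_D)=0$ for all $\eta$. Then $\mathcal Q_k\to\mathcal Q_{k+1}$ is surjective by Nakayama's lemma. The sequence therefore stabilizes at a sheaf $\mathcal Q$, which represents sections on the formal completion along $D$.

Over an Artin algebra these are exactly the sections on $S\setminus\operatorname{Sing}\eta$. This is Grothendieck's Lefschetz theorem for an ample divisor in a projective scheme of depth at least $2$ at its closed points [SGA 2, XII, 2.4].

By (2.2) and Nakayama's lemma, restriction to $\ell$ is a closed embedding $\operatorname{Spec}\operatorname{Sym}\mathcal Q\to V'\times Y$. Let $Y^G$ be the fibre over $s$. ∎

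Put $Y^{G,\rm reg}=Y^G\cap Y^{\rm reg}$. It is empty unless $\kappa\mid n$. For $n=\kappa d$, its quotient by $\Gamma$ is $M_d$ or $\widehat M_d$.

By (2.2) and Serre duality, $H^2(\operatorname{ad}P(-\ell))$ and $H^2(\operatorname{ad}P(-\ell-C))$ vanish. So $\widehat M_d$ is smooth of dimension $2hd$, and the restriction map $\operatorname{res}_C:\widehat M_d\to\operatorname{Bun}_G(C)$ is smooth. Consequently $\operatorname{res}_C^*\Theta$ is a reduced divisor. Its complement is $M_d$.

Define $\widehat U_d$ as the closure of $\widehat M_d$ in $\widehat{\mathcal N}_{\kappa d}$, and let $\widehat X_d$ be its normalization. By (c) we get projective birational maps $\widehat U_d\to U_d$ and $\widehat X_d\to X_d$. Since $U_d$ is a cone, Borel's theorem shows that **every nonempty closed $\mathbb T$-stable subset of $\widehat U_d$ or $\widehat X_d$ contains a fixed point.**

### 2.4. Factorization

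We need an explicit form of the factorization of [BFG].

For a plane datum, the map $v\mapsto(0,(x-B_1)^{-1}Iv,v)$ trivializes $\mathcal E_\eta$ wherever $x-B_1$ is invertible. This *vertical frame* extends the framing along vertical lines. A framed bundle has a $G$-structure exactly when the tensor $s$, taken constant in this frame, is regular on $\mathbb A^2$.

There is a similar horizontal frame, and the transition function between the two is
$$g(x,y)=1+J(y-B_2)^{-1}(x-B_1)^{-1}I .$$
Both frames are compatible with extension of structure group. So for $(p_0,\xi)\in M_1$, with $p_0=(x_0,y_0)$, the $SL_2$ case gives
$$g=\exp\frac{\xi}{(x-x_0)(y-y_0)} .$$
For this bundle $B_1-x_0$ and $B_2-y_0$ are nilpotent, and $JB_1^rI=x_0^r\xi$. In particular $U_1=X_1=\mathbb A^2\times\overline O$.

**Lemma 2.** *For $d=\sum d_i$ there is an étale map $\Phi:(\prod U_{d_i})_{\rm disj}\to U_d$, defined where the spectra of the operators $B_1$ are disjoint. These maps are symmetric and associative. On bundles they commute with extension of structure group.*

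*Proof.* Suppose $W=\bigoplus W^{(i)}$, where the summands are $B_1$-stable and have disjoint spectra. The diagonal blocks of a datum are again data. Conversely, the off-diagonal blocks of $B_2$ are uniquely determined by
$$B_1^{(i)}B_2^{(ij)}-B_2^{(ij)}B_1^{(j)}+I^{(i)}J^{(j)}=0 .$$
So $(\prod\mathcal N_{n_i})_{\rm disj}\to\mathcal N_n$ is a base change of the étale addition map on tuples of disjoint divisors in $\mathbb A^1$.

Consider the open set where $x$ is not an eigenvalue of $B_1$ on $W''=\bigoplus_{j\ne i}W^{(j)}$. There the complex of the $i$-th block embeds in the total complex. On the middle term the embedding is $(u,u',v)\mapsto(u,u'+u'',v)$, where $u''\in W''$ is the unique vector for which the image under $\mathsf b$ lies in $W^{(i)}$. The quotient complex is acyclic, and the vertical frames correspond.

Hence the total datum is a $G$-bundle if and only if every block is, and in that case it is obtained by gluing the blocks along their vertical frames. Taking closures proves the lemma. ∎

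Define binary forms in $(u,v)$ by
$$t_r=\kappa^{-1}\operatorname{tr}(uB_1+vB_2)^r\quad(r\ge1),\qquad j_r=J(uB_1+vB_2)^rI\quad(r\ge0).\tag{2.3}$$
Their coefficients have degrees $r$ and $r+2$ respectively. Let $A'_d\subset\mathbb C[U_d]$ be the subalgebra they generate.

Write points of $U_1^d$ as $(p_i,\xi_i)$, with $p_i=(x_i,y_i)$. Then
$$\Phi^*t_r(1,0)=\sum x_i^r,\qquad\Phi^*j_r(1,0)=\sum x_i^r\xi_i,\qquad \Phi^*\det B_1=(x_1\cdots x_d)^\kappa .\tag{2.4}$$
The map $\Phi$ is dominant, and the forms are equivariant for $SL_2$ acting on the plane. So $j_r$ takes values in $\mathfrak g$, and $A'_d$ is generated by the coefficients of $t_1,\dots,t_d$ and $j_0,\dots,j_{d-1}$. Also, $\det B_1$ is a $\kappa$-th power in $A'_d$.

## 3. The local structure of $\widehat U_d$

The blown-up affine plane is covered by the charts
$$\Omega_1=\operatorname{Spec}\mathbb C[x,y/x],\qquad\Omega_2=\operatorname{Spec}\mathbb C[x/y,y],$$
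with origins $o_1,o_2$. For $\lambda\in Q$, let $P_\lambda$ be the framed bundle induced from $T$ with
$$V_{P_\lambda}=\bigoplus_\mu V_\mu\otimes\mathcal O(-\langle\mu,\lambda\rangle C).$$
It has instanton number $d_\lambda$. Put $N_\lambda=H^1(\operatorname{ad}P_\lambda(-\ell))$, a space of dimension $2hd_\lambda$.

The bundle $P_\lambda$ is trivialized on $\Omega_1$ by $x^\lambda$, and on $\Omega_2$ by $y^\lambda$. Its restriction to $\Omega_i$ is therefore the trivial bundle on the standard plane, with $\mathbb T$ acting through the automorphism
$$\tau_1=(q_1,\ q_2/q_1,\ zq_1^\lambda)\qquad\text{or}\qquad\tau_2=(q_1/q_2,\ q_2,\ zq_2^\lambda).$$
In Theorem C(1), $\mathbb T$ acts on $U_{d_i}$ through $\tau_i$.

By (b) and Lemma 1, a point of $\widehat U_d$ consists of a framed $G$-bundle and a cycle; here we use that $G$-structures extend across finite sets. If the bundle is $T$-fixed, then $T$ acts on it by automorphisms extending the action on the framing. This reduces its structure group to $Z_G(T)=T$. Hence every $\mathbb T$-fixed point has the form
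$$(P_\lambda,\ n_1o_1+n_2o_2),\qquad \kappa d_\lambda+n_1+n_2=\kappa d .$$

Fix any point of $\widehat{\mathcal N}_{\kappa d}$ of this form, and a datum $\eta\in Y^G$ with closed orbit over it. The group $H=\mathbb T\times GL_{n_1}\times GL_{n_2}$ acts on $Y^G$ and fixes $\eta$. We lift the action of $\mathbb T$ so that it is trivial on the fibres of $\mathcal H^1(\mathcal E_\eta)$.

Compactify $\Omega_i$ to a projective plane. Let $Y_i$ be the scheme $Y^G$ for this plane with $n=n_i$, based at the zero datum. Let $H$ act on it through $\tau_i$ and $GL_{n_i}$, with the same normalization. Then $\mathcal E_\eta$ and the complex of $0\in Y_i$ have the same restriction to $\Omega_i$, including equivariant structures and $G$-structures.

### Deformation functors

We work with Artin algebras $A$ carrying an algebraic action of $H$. A *small extension* is an equivariant surjection $A'\to A$ whose kernel $\mathfrak a$ is killed by the maximal ideal. A map of functors $D\to D'$ is *smooth* if
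$$D(A')\to D(A)\times_{D'(A)}D'(A')$$
is onto for every small extension. For an $H$-scheme $Z$ with a fixed base point, $h_Z(A)$ denotes the set of based equivariant maps $\operatorname{Spec}A\to Z$.

Let $S$ be the blowup or one of the two planes. Let $\mathcal E$ be its base complex and $P$ its base $G$-bundle. For an invariant open set $\Omega\subset S$, let $D_\Omega(A)$ be the set of isomorphism classes of the following equivariant data:

* a perfect complex on $\Omega_A$, with an identification of its derived closed fibre with $\mathcal E|_\Omega$;
* a reduction to $G$ of the resulting vector bundle away from the points $o_i$, deforming $P$;
* a framing of this $G$-bundle along $\ell\cap\Omega$, deforming the given one.

Since $H$ is reductive, equivariant Ext and cohomology groups are the invariants in the ordinary ones. So whenever an obstruction group below vanishes, the lift can be chosen equivariantly.

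**Lemma 3.** *The maps $h_{Y^G}\to D_{\widehat{\mathbb P}^2}$ and $h_{Y_i}\to D_{\mathbb P^2}$ are smooth.*

*Proof.* We treat the blowup; the argument for the plane is the same with only one block. Let $\mathcal M^{-1},\mathcal M^0,\mathcal M^1$ be the terms of (2.1). The groups $H^1(\mathcal O)$, $H^1(\mathcal O(\pm C))$, $H^2(\mathcal O(-\ell))$ and $H^2(\mathcal O(-F))$ vanish. Hence
$$\operatorname{Ext}^1(\mathcal M^k,\mathcal M^k)=\operatorname{Ext}^2(\mathcal M^k,\mathcal M^{k-1})=0 .$$
Take a datum over $A$ with complex $\mathcal E_A$, and a lift $\widetilde{\mathcal E}\in D_S(A')$.

*Step 1: $\widetilde{\mathcal E}$ is represented by a complex with the same terms.* The map $\mathcal M^1_A[-1]\to\mathcal E_A$ lifts to $\widetilde{\mathcal E}$, because $\operatorname{Ext}^2(\mathcal M^1,\mathcal E)=0$. Its cone lifts the $A$-flat sheaf $\mathcal C_A=\operatorname{coker}\mathsf a$, so it is an $A'$-flat sheaf $\widetilde{\mathcal C}$.

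The surjection $\mathcal M^0_A\to\mathcal C_A$ lifts to $\widetilde{\mathcal C}$, because $\operatorname{Ext}^1(\mathcal M^0,\mathcal C)=0$ on the closed fibre. The kernel of the lift is a flat deformation of $\mathcal M^{-1}$, hence is trivial. Thus $\widetilde{\mathcal E}$ is given by lifts of $\mathsf a$ and $\mathsf b$.

*Step 2: these lifts can be put in the form (2.1).* On $\ell$, write $\mathsf a=\zeta_1\mathsf a_1+\zeta_2\mathsf a_2$ and $\mathsf b=\zeta_1\mathsf b_1+\zeta_2\mathsf b_2$. Then $\mathsf b_i\mathsf a_i=0$, and $\gamma=\mathsf b_2\mathsf a_1=-\mathsf b_1\mathsf a_2$ is invertible. So the middle term splits as
$$\operatorname{im}\mathsf a_1\oplus\operatorname{im}\mathsf a_2\oplus(\ker\mathsf b_1\cap\ker\mathsf b_2),$$
and the framing identifies the last summand with $V\otimes A'$.

Factor $\gamma=\gamma_+\left(\begin{smallmatrix}1&0\\ \delta&1\end{smallmatrix}\right)$ with $\gamma_+$ block upper triangular. This factorization exists and is unique, since $\gamma$ is block lower unitriangular over $A$. The matrix $\gamma_+$ extends to an automorphism of $W_0(\ell)\oplus W_1(F)$.

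After these changes of basis, $\mathsf a$ and $\mathsf b$ agree with (2.1) except possibly in the coefficients of $z_0$. The terms of $\mathsf b\mathsf a=0$ which are linear in $z_0$ force these coefficients to have the form (2.1). The term in $z_0^2$ is the ADHM equation.

All changes of basis were canonical and trivial over $A$. So we obtain an equivariant lift of the datum. It lies in $Y^G$ by Lemma 1. ∎

**Lemma 4.** *The restriction maps $D_{\widehat{\mathbb P}^2}\to D_{\Omega_1}\times D_{\Omega_2}$ and $D_{\mathbb P^2}\to D_{\Omega_i}$ are smooth. For a square-zero algebra $A=\mathbb C\oplus\mathfrak a$, the following also hold.*

1. *The classes in $D_{\widehat{\mathbb P}^2}(A)$ which are trivial on both $\Omega_i$ form the space $(N_\lambda\otimes\mathfrak a)^H$.*
2. *The map $h_{Y_i}(A)\to D_{\Omega_i}(A)$ is injective.*

*Proof.* Cover $S$ by its toric affine charts. Each $o_i$ lies in only one chart. On the other charts, and on all overlaps, a deformation is simply a framed $G$-bundle.

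Suppose we are given a global deformation over $A$ and lifts to $A'$ on the $\Omega_i$. Choose lifts on the remaining charts, and lifts of the gluing isomorphisms on the overlaps. This is possible because these sets are affine. The failure of the cocycle condition is an invariant class in $H^2(\operatorname{ad}P(-\ell))\otimes\mathfrak a=0$, so the gluing maps can be corrected.

They then define a bundle off the points $o_i$. Glue it to the given complexes along $\Omega_i\setminus o_i$ by Mayer–Vietoris. This proves smoothness.

A locally trivial first-order deformation is given by an invariant Čech $1$-cocycle in $\operatorname{ad}P(-\ell)\otimes\mathfrak a$. An automorphism of the trivial deformation on $\Omega_i$ gives a section of $\operatorname{ad}P\otimes\mathfrak a$ on $\Omega_i\setminus o_i$, and this section extends over $o_i$. So two cocycles give isomorphic deformations exactly when they are cohomologous. This proves (1).

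For (2), restrict the complex to the origin. Its differential is zero on the closed fibre. Over $A$, the differential is therefore the connecting homomorphism of the deformation, which is an isomorphism invariant. Its entries are $\pm B_1,\pm B_2,I,J$. ∎

The next lemma is an equivariant form of Schlessinger's argument for the uniqueness of hulls [Sc].

**Lemma 5.** *Let $h_Z\to D$ and $h_{Z'}\to D$ be smooth, where $Z,Z'$ are of finite type and $D(\mathbb C)$ is a point. Suppose the second map is injective on square-zero algebras. Then there is an equivariant isomorphism of completions $Z^\wedge\cong(N\times Z')^\wedge$ over $D$, for some $H$-module $N$.*

*Proof.* By smoothness, we can construct maps $\phi:Z^\wedge\to Z'^\wedge$ and $\psi:Z'^\wedge\to Z^\wedge$ over $D$, order by order. By injectivity, $\phi\psi$ is the identity to first order. So $\phi$ is onto on tangent spaces. Let $N$ be the kernel.

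Choose an equivariant map $Z^\wedge\to N^\wedge$ whose differential restricts to the identity of $N$. Together with $\phi$ it gives a map $u:Z^\wedge\to(N\times Z')^\wedge$ over $D$, which is bijective on tangent spaces. By smoothness of $h_Z\to D$, its first-order inverse extends to a formal map $u'$.

Both $uu'$ and $u'u$ are the identity to first order. They therefore induce surjective endomorphisms of complete Noetherian local rings, and such endomorphisms are automorphisms. So $u$ is an isomorphism. ∎

### Proof of Theorem C(1)

Let $\Sigma\subset Y^G$ be an $H$-stable Luna slice to the $\Gamma$-orbit of $\eta$. Since $\Gamma\times\Sigma\to Y^G$ is smooth, Lemma 3 implies that $h_\Sigma\to D_{\widehat{\mathbb P}^2}$ is smooth. Lemmas 3–5 now give
$$\Sigma^\wedge\cong(N\times Y_1\times Y_2)^\wedge\quad\text{over }D_{\Omega_1}\times D_{\Omega_2}.\tag{3.1}$$
By Lemma 4, there is a natural surjection $(N\otimes\mathfrak a)^H\to(N_\lambda\otimes\mathfrak a)^H$ for every $H$-module $\mathfrak a$. So there is an equivariant surjection $N\to N_\lambda$.

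The complement of $Y^{\rm reg}$ is the support of the direct image of
$$\operatorname{coker}\mathsf b\oplus\operatorname{coker}\mathsf a^\vee=\mathcal H^1(\mathcal E)\oplus\mathcal H^1(\mathcal E^\vee),$$
formed for the universal complex. This direct image commutes with base change. Over an Artin algebra it depends only on the restrictions of the complex to the $\Omega_i$. Hence (3.1) preserves its Fitting ideal $\mathfrak f$.

The ideal of the closure of the regular locus is the $\mathfrak f$-power torsion, and its formation commutes with completion. Denoting these closures by bars, we get
$$\overline\Sigma^\wedge\cong(N\times\overline Y_1\times\overline Y_2)^\wedge.\tag{3.2}$$

The cone $\overline Y_i$ is nonempty exactly when $n_i=\kappa d_i$ for an integer $d_i$. So the fixed points of $\widehat U_d$ are indexed by $\Pi_d$.

For such a point, comparing dimensions in (3.2) gives
$$2hd+n_1^2+n_2^2=\dim N+(2hd_1+n_1^2)+(2hd_2+n_2^2).$$
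Thus $\dim N=2hd_\lambda$, and so $N\cong N_\lambda$. In particular $GL_{n_1}\times GL_{n_2}$ acts trivially on $N$. Take invariants of this group in (3.2). Luna's slice theorem gives
$$\widehat U_d^{\,\wedge}\cong(N_\lambda\times U_{d_1}\times U_{d_2})^\wedge .\qquad\blacksquare$$

This isomorphism matches the boundaries. Since normalization commutes with completion, the fixed points of $\widehat X_d$ are also indexed by $\Pi_d$, and
$$\widehat X_d^{\,\wedge}\cong(N_\lambda\times X_{d_1}\times X_{d_2})^\wedge .\tag{3.3}$$

## 4. Cohomology vanishing

**Lemma 6.** *The variety $X_d$ has symplectic singularities, and $\widehat X_d$ has rational Gorenstein singularities. The complement of $\widehat M_d$ in $\widehat X_d$ has codimension at least $2h-2$.*

*Proof.* The space $M_d$ carries the usual symplectic form, given by Serre duality.

If $G\ne SL_2$, then $h\ge3$, so the singular locus of $X_d$ has codimension at least $4$. By Flenner's theorem [Fl], $2$-forms on the smooth locus then extend to any resolution. If $G=SL_2$, the Gieseker space is a symplectic resolution. So the singularities are symplectic, and hence rational Gorenstein [Be].

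By (3.3), the assertions about $\widehat X_d$ hold near its fixed points. Hence they hold everywhere. ∎

Let $E\subset\widehat X_d$ be the closure of $\operatorname{res}_C^*\Theta$.

**Lemma 7.** *The divisor $E$ is Cartier, $\mathcal O(-\kappa E)\cong\mathcal L$, and $2K_{\widehat X_d}\sim2hE$.*

*Proof.* By Lemma 6, identities between divisors may be checked on $\widehat M_d$.

Let $F=\{\zeta_1=0\}$. Restrict (2.1) to $C$ and to $F$, and twist by $\mathcal O(-1)$. Up to sign this gives
$$R\Gamma(C,\mathcal E|_C(-1))=[W_0\xrightarrow{\delta}W_1],\qquad R\Gamma(F,\mathcal E|_F(-1))=[W_1\xrightarrow{B_1}W_0].$$
By (f),
$$\operatorname{div}\det\delta=\kappa E,\qquad\operatorname{div}\det B_1=\kappa\operatorname{res}_F^*\Theta .$$
The first identity gives $\mathcal O(-\kappa E)\cong\mathcal L$. By (c) and (2.4), the function $\det(\delta B_1)$ is a $\kappa$-th power. So $E+\operatorname{res}_F^*\Theta$ is principal.

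Consider the open set of points whose cycle misses $F$. By (b), the stabilizers of its closed orbits act trivially on the vector bundle $\mathcal E|_F$. This bundle therefore descends to the quotient, by Kempf's lemma. Pull it back to $\widehat X_d$. Its reduction to $G$ extends from $\widehat M_d$, because $\widehat X_d$ is normal and the orbit of $s$ is closed.

Thus $\operatorname{res}_F$ extends to this open set. There $\operatorname{res}_F^*\Theta$ is Cartier, and hence so is $E$. The $GL_2$-translates of the open set cover $\widehat X_d$.

Finally, the tangent space to $\widehat M_d$ is $H^1(\operatorname{ad}P(-\ell))$. Its dual is
$$H^1(\operatorname{ad}P(C-2\ell))\cong H^1(\operatorname{ad}P(C-\ell)).$$
The natural map from the tangent bundle to the cotangent bundle represents $R\Gamma(C,\operatorname{ad}P|_C(-1))$. Its determinant is a section of $\mathcal O(2K)$ with divisor $2hE$, by (f). ∎

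**Proposition 8.** *For $i>0$ and $a\le h$ we have $H^i(\widehat X_d,\mathcal O(aE))=0$. For $a\ge0$ we have $H^0(\widehat X_d,\mathcal O(aE))=A_d$.*

*Proof.* Rational Gorenstein singularities are canonical. By Lemma 7,
$$aE-K\sim_{\mathbb Q}\tfrac{h-a}{\kappa}\,c_1(\mathcal L).$$
This is nef over $X_d$. It is also relatively big, since $\widehat X_d\to X_d$ is birational. Relative Kawamata–Viehweg vanishing [KMM, 1-2-5 and 1-2-6] kills the higher direct images of $\mathcal O(aE)$, and $X_d$ is affine.

For $a\ge0$ we have $A_d\subset H^0(\mathcal O(aE))\subset H^0(M_d,\mathcal O)=A_d$. ∎

## 5. Normality

We prove that $A_d=A'_d$.

### 5.1. Lifting functions to higher instanton number

**Proposition 9.** *Let $d\ge1$. If $A_d$ and $A'_d$ agree in degree $k$, then so do $A_{d-1}$ and $A'_{d-1}$.*

*Proof.* Let $E^\circ\subset E\cap\widehat M_d$ be the locus where $P|_C$ has type $\theta^\vee$. It is smooth and open in $E$.

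We claim that $E\setminus E^\circ$ has codimension at least $2$ in $E$. Inside $\widehat M_d$ this follows from (f). On the boundary it follows from Lemma 6 when $h\ge3$. For $SL_2$, the only boundary stratum of codimension $2$ in $\widehat U_d$ is the irreducible variety $\widehat M_{d-1}\times\widehat{\mathbb A}^2$, and $\det\delta$ is not identically zero on it. This proves the claim.

Since $E$ is Cartier in a Cohen–Macaulay variety, it is Cohen–Macaulay. So functions on $E^\circ$ extend to $E$. By Proposition 8, $H^1(\mathcal O(-E))=0$. Therefore
$$A_d\longrightarrow H^0(E^\circ,\mathcal O)\quad\text{is surjective.}\tag{5.1}$$

Let $P\in E^\circ$. All summands of $\operatorname{ad}P|_C$ have degree at least $-2$, so $H^1(C,\operatorname{ad}P|_C(m))=0$ for $m\ge1$. Hence $P$ is isomorphic to $P_{\theta^\vee}$ on the formal neighbourhood of $C$.

By the theorem on formal functions, the multiplicity in (c) depends only on this neighbourhood. For $P_{\theta^\vee}$ it equals $\kappa$. Thus $\pi|_{E^\circ}=\iota\rho$ for an equivariant morphism $\rho:E^\circ\to M_{d-1}$. Here $\iota:\mathcal N_{\kappa(d-1)}\to\mathcal N_{\kappa d}$ is the closed embedding which adds a zero datum.

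The map $\rho$ is onto. Indeed, given a bundle in $M_{d-1}$, trivialize it on a ball around the origin, twist its pullback along $C$ by $\theta^\vee$, and apply GAGA.

Now let $f\in A_{d-1}$ have degree $k$. By (5.1), $\rho^*f$ is the restriction of some $\tilde f\in A_d$ of degree $k$. By hypothesis $\tilde f\in A'_d$. Then $\rho^*f=\rho^*\iota^*\tilde f$, so $f=\iota^*\tilde f$. Since $\iota^*$ preserves the generators (2.3), we get $f\in A'_{d-1}$. ∎

### 5.2. Functions of small degree

By Lemma 2, $\Phi^*$ embeds $A_d$ into the symmetric elements of $A_1^{\otimes d}[(x_i-x_j)^{-1}]$. The variables $x_i,y_i$ have degree $1$, and the coordinates of $\xi_i$ have degree $2$.

This ring has a second grading, by total degree in the $\xi_i$. For $f\ne0$, let $\operatorname{in}f$ be the component of $\Phi^*f$ of lowest $\xi$-degree.

Replacing $\xi_i$ by $\epsilon^2\xi_i$ multiplies $B_1^{(i)}-x_i$, $B_2^{(i)}-y_i$, $I^{(i)}$ and $J^{(i)}$ by $\epsilon$. The off-diagonal blocks in Lemma 2 are then $O(\epsilon^2)$. Hence
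$$\operatorname{in}t_r=\sum_i(ux_i+vy_i)^r,\qquad\operatorname{in}j_r=\sum_i(ux_i+vy_i)^r\xi_i .\tag{5.2}$$
We call the coefficients of these forms *power sums*.

**Lemma 10.** *The function $\operatorname{in}f$ has no poles.*

*Proof.* Let $\Psi$ be the factorization map defined using $B_2$ instead of $B_1$. Formula (5.2) holds for $\Psi$ too.

Choose $\mathbf p=(p_i)$ with distinct $x_i$ and distinct $y_i$. Both $\Phi$ and $\Psi$ are étale at $(\mathbf p,0)$, and they send it to the same point. So $\Psi^{-1}\Phi$ is an automorphism of the formal neighbourhood of $(\mathbf p,0)$ in $U_1^d$.

Let $\mathfrak b$ be the ideal generated by the coordinates of the $\xi_i$. By (5.2), the Vandermonde determinant and Nakayama's lemma, the coefficients of the $j_r$ generate $\mathfrak b$ in either chart. So the automorphism preserves $\mathfrak b$.

Modulo $\mathfrak b$, the coefficients of the $t_r$ contain a system of local coordinates, and they have the same expression in both charts. The same is true of the $j_r$ modulo $\mathfrak b^2$. So the automorphism is the identity on $\mathcal O/\mathfrak b$ and on $\mathfrak b/\mathfrak b^2$, and hence on $\operatorname{gr}_{\mathfrak b}\mathcal O$.

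Therefore $\Phi^*f$ and $\Psi^*f$ have the same lowest term. The first has poles only along divisors $x_i=x_j$, and the second only along divisors $y_i=y_j$. So the common lowest term has none. ∎

**Lemma 11.** *For all $\xi\in O$ and $a,b\in\mathbb C$, the polynomial $\varphi=\operatorname{in}f$ satisfies*
$$\varphi(p,a\xi;\ p,b\xi;\ \dots)=\varphi(p,(a+b)\xi;\ p,0;\ \dots).\tag{5.3}$$

*Proof.* For $SL_2$, consider the 't Hooft data
$$B_1=\begin{pmatrix}x_1&0\\0&x_2\end{pmatrix},\quad B_2=\begin{pmatrix}y_1&0\\0&y_2\end{pmatrix},\quad I=\begin{pmatrix}0&1\\0&1\end{pmatrix},\quad J=\begin{pmatrix}a&b\\0&0\end{pmatrix}.$$
Put $e=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. For $x_1\ne x_2$ this datum is $\Phi(p_1,ae;\,p_2,be)$. For $p_1=p_2$, its $GL_2$-invariants depend on $a,b$ only through $a+b$.

Choose a long-root embedding $SL_2\to G$ which takes $e$ to $\xi$. The induced map on $M_2$ extends to a map $U_2(SL_2)\to X_2$, because $U_2(SL_2)$ is normal [CB] and its boundary has codimension $2$.

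Compose this with the factorization map $(X_2\times X_1^{d-2})_{\rm disj}\to X_d$. By Lemma 2, the function $\Phi^*f(p_1,a\xi;\,p_2,b\xi;\dots)$ extends across $x_1=x_2$, and at $p_1=p_2$ it depends on $a,b$ only through $a+b$. Each homogeneous component in the variables $(a,b,\xi_3,\dots,\xi_d)$ inherits this property. ∎

**Lemma 12.** *Let $\varphi\in(A_1^{\otimes d})^{S_d}$ be homogeneous of degree $k\le d$ and of $\xi$-degree $m$. If $\varphi$ satisfies (5.3), then it is a polynomial in the power sums.*

*Proof.* Decompose $\varphi=\sum\varphi_{\mathbf m}$ by multidegree in $\xi_1,\dots,\xi_d$. Note that $2m\le d$. The component of multidegree $(1^m,0^{d-m})$ lies in
$$\big((\mathfrak g^*[x,y])^{\otimes m}\big)^{S_m}\otimes\mathbb C[p_{m+1},\dots,p_d]^{S_{d-m}} .$$

Every element of this space is the corresponding component of a polynomial in power sums. Indeed, products of $m$ power sums linear in $\xi$ span the first factor. The second factor is generated by the functions
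$$\sum_{i>m}x_i^ry_i^s=\sum_{i=1}^d x_i^ry_i^s-\sum_{i\le m}x_i^ry_i^s,$$
and multiplication by the last sum preserves the first factor.

Power sums satisfy (5.3). After subtracting a polynomial in them, we may therefore assume that this component of $\varphi$ is zero. We claim that then $\varphi=0$.

If not, choose $\varphi_{\mathbf m}\neq0$ for which the number $l$ of nonzero entries of $\mathbf m$ is maximal. By symmetry we may take $m_1\ge\dots\ge m_l>0$. Our assumption gives $l<m$ and $m_1\ge2$.

For $j>l$, apply (5.3) to the pair $(1,j)$, and extract the part of degree $m_i$ in each remaining $\xi_i$. The terms involving both $a$ and $b$ vanish, by maximality of $l$. By symmetry we obtain
$$\big(a^{m_1}+b^{m_1}-(a+b)^{m_1}\big)\,\varphi_{\mathbf m}\big|_{p_j=p_1}=0 .$$
So $\varphi_{\mathbf m}$ vanishes on $p_j=p_1$ for each $j>l$.

Expand $\varphi_{\mathbf m}$ in the variables $p_j-p_1$ for $j>l$. Every monomial must involve all $d-l$ of these indices. Hence $k\ge(d-l)+2m>d$, a contradiction. ∎

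### Proof of Theorems A and C(2)

Let $0\ne f\in A_d$ have degree $k\le d$. By Lemmas 10–12 and (5.2), some element of $A'_d$ of degree $k$ has the same lowest term as $f$. Subtracting it gives either zero or an element whose lowest $\xi$-degree is larger. By Lemma 10 the lowest $\xi$-degree is at most $k/2$, so the process ends. Thus $f\in A'_d$.

So $A_d$ and $A'_d$ agree in degree $k$ for all $d\ge k$. By Proposition 9 and descending induction, they agree in degree $k$ for every $d$.

Since $A'_d\subset\mathbb C[U_d]\subset A_d$, we conclude that $U_d=X_d$. Together with Lemma 6 and §2.4, this proves Theorem A.

By Theorem C(1), $\widehat U_d$ is now normal at its fixed points, and hence everywhere. So $\widehat U_d=\widehat X_d$, and §4 gives Theorem C(2). ∎

## 6. The blowup equations

### Proof of Theorem B

By Proposition 8, $Z_d$ is the equivariant Euler characteristic of $\mathcal O(aE)$ on $\widehat U_d$ for $0\le a\le h$.

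By the localization theorem [Th], the class of $\mathcal O(aE)$ is a linear combination of the classes of the fixed points, with coefficients in $\mathbb C(\mathbb T)$. Suppose the Zariski tangent space at a fixed point has no trivial weight. Then specialization to the tangent cone computes its coefficient (cf. [BFQ]). The coefficient is the weight of the fibre times the character of the associated graded local ring, read as a rational function. We compute these two factors.

*The local ring.* For $k\ge0$ we have
$$H^1(\mathcal O(-kC-\ell))=\mathbb C[x,y]/(x,y)^k .$$
The space $H^1(\mathcal O(kC-\ell))$ has the basis $x^{-i}y^{-j}$, with $i,j\ge1$ and $i+j\le k$. So $N_\lambda$ has no trivial weight, and $\operatorname{ch}\mathbb C[N_\lambda]=L_\lambda^{-1}$.

The tangent spaces at the vertices of the cones $U_{d_i}$ have no trivial weights either. By Theorem C(1), the local character at $\nu$ is $c_\nu$.

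*The fibre.* By Lemma 7,
$$\mathcal O(-\kappa E)=\det R\Gamma\big(C,\mathcal E(C)|_C\big).$$
This identification is equivariant, because the canonical section is invariant. We compute the contribution of each summand of $\mathcal E$.

* A summand $\mathcal O_{o_i}[-1]$ contributes the class $1-q_i^{-1}$, whose determinant is $q_i$. There are $\kappa d_i$ such summands.
* A summand $z^\mu\mathcal O(-kC)$, with $k=\langle\mu,\lambda\rangle$, contributes the determinant $z^{k\mu}(q_1q_2)^{k(k-1)/2}$. For $k\ge0$ this is the determinant of the space of binary forms of degree $k-1$, twisted by $z^\mu$. For $k<0$ the same formula results from $H^1$.

Summing over the weights of $V$, we have
$$\sum\langle\mu,\lambda\rangle=0,\qquad\sum\langle\mu,\lambda\rangle\mu=\kappa\lambda^*,\qquad\sum\langle\mu,\lambda\rangle^2=2\kappa d_\lambda .$$
So the fibre of $\mathcal O(-\kappa E)$ has weight $w_\nu^\kappa$. Since $E$ is Cartier, the fibre of $\mathcal O(aE)$ has weight $w_\nu^{-a}$. This proves the theorem. ∎

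### Proof of the Corollary

We follow [NY1, NY2]. Since $h\ge2$, Theorem B applies for $a=0,1,2$. Combine these three equations with the coefficients
$$1,\qquad-(q_1^d+q_2^d),\qquad q_1^dq_2^d .$$
The terms with $d_1=d$ or $d_2=d$ cancel, and the stated recursion remains.

Write $\log Z=\sum_{m\ge1}\mathcal F_m\mathfrak q^m$ and
$$\Delta_{m,\lambda,a}=q_1^{-am}\mathcal F_m(q_1,q_2/q_1,zq_1^\lambda)+q_2^{-am}\mathcal F_m(q_1/q_2,q_2,zq_2^\lambda)-\mathcal F_m(q_1,q_2,z).$$
Then Theorem B becomes
$$1=\sum_\lambda\frac{\mathfrak q^{d_\lambda}\big((q_1q_2)^{d_\lambda}z^{\lambda^*}\big)^{-a}}{L_\lambda}\exp\Big(\sum_m\Delta_{m,\lambda,a}\,\mathfrak q^m\Big).$$

Suppose that $\varepsilon_1\varepsilon_2\mathcal F_m$ is holomorphic at the origin for all $m<d$. For these $m$, the function $\Delta_{m,\lambda,a}$ has at most simple poles along $\varepsilon_1=0$, $\varepsilon_2=0$ and $\varepsilon_1=\varepsilon_2$. The residues cancel; in the last case this uses the symmetry $q_1\leftrightarrow q_2$. Also, $L_\lambda$ is nonzero at the origin when $z$ is regular.

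Comparing coefficients of $\mathfrak q^d$ now shows that $\Delta_{d,0,a}$ is holomorphic for $a=0,1,2$. The linear combination of these three functions with the coefficients above equals $-(1-q_1^d)(1-q_2^d)\mathcal F_d$. So $\varepsilon_1\varepsilon_2\mathcal F_d$ is holomorphic, which completes the induction. ∎
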